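\documentclass{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[ruled,linesnumbered]{algorithm2e}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\KL}{\mathrm{KL}}
\newcommand{\nnz}{\mathrm{nnz}}
\newcommand{\tO}{\tilde{O}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{\bf Sampling from Log-Concave Densities over Polytopes\\ via Billiards and Recentering}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study sampling from a log-concave density $\pi\propto e^{-f}$ on a polytope defined by $m$ inequalities in $\R^d$. When $m=O(d)$ and $f$ is $O(1)$-Lipschitz on a polytope of bounded radius, Mangoubi and Vishnoi obtained a runtime of $\tO(d^4)$ from a warm start. For the uniform distribution, the best known runtime is $\tO(d^{\omega+1})$, due to Gu, Shi, Tian and Yang, where $\omega$ is the matrix multiplication exponent. We give an algorithm with expected runtime $\tO(d^{2.5})$ that needs no warm start. For general $m$ the runtime is $\tO(\min\{m^2\sqrt d,\ d^{1.5}\nnz(A)+d^{\omega+1/2}\})$, where $A$ is the constraint matrix. For an $L$-Lipschitz $f$ and radius $R$, the algorithm evaluates $f$ only $\tO(1+L^2R^2)$ times. The main ingredients are 1) a billiard with randomized reflections, for which one identity yields both entropy contraction and a bound on the number of reflections away from equilibrium, and 2) a recentering scheme that finds a good inscribed ellipsoid from polylogarithmically many samples.
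\end{abstract}

\tableofcontents
\newpage

\section{Introduction}

Let $K:=\{x\in\R^d: Ax\le b\}$ be a polytope, with $A\in\R^{m\times d}$ and $b\in\R^m$, and let $f:K\to\R$ be convex. The task is to draw a point from the distribution $\pi\propto e^{-f}$ on $K$. Examples include posterior distributions under linear constraints, the exponential mechanism of differential privacy, and the distributions used in volume computation. Linear programming is a limiting case, in which $f$ is a steep linear function. We write $\nnz(A)$ for the number of non-zero entries of $A$, $T_f$ for the cost of evaluating $f$, and $\omega$ for the matrix multiplication exponent.

Most work on this problem builds on interior point methods. For $f\equiv0$, the Dikin walk of \cite{KN} mixes in $\tO(md)$ steps from a warm start, that is, from a distribution whose density is at most a bounded multiple of $\pi$. Lewis weights lower this to $\tO(d^2)$ steps \cite{CK,LuY}; see \cite{Kook} for the history of that bound. Riemannian Hamiltonian Monte Carlo takes $\tO(md^{2/3})$ steps \cite{LV18}. Recently, Gu, Shi, Tian and Yang \cite{GSTY} reached $\tO(m)$ steps without a warm start. In these results a step costs $\tO(md^{\omega-1})$ operations. Samplers for general convex bodies must first round the body, which takes nearly $d^3$ membership queries with the best current method \cite{JLLV,LPST}.

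For an $L$-Lipschitz $f$ and a polytope inside a ball of radius $R$, Mangoubi and Vishnoi \cite{MV23} introduced a regularized Dikin walk; see also \cite{JC}. In \cite{MV24} they used inverse maintenance to bring its runtime from a warm start down to
\begin{equation}\label{eq:MV}
\tO\big((md+dL^2R^2)\,(\nnz(A)+d^2+T_f)\big),
\end{equation}
and they asked how close sampling can come to the runtime of linear programming.

\medskip\noindent
\textbf{Our contributions.}
We give an algorithm that improves on \eqref{eq:MV} and on the later results above, and that starts from any interior point (Theorem~\ref{thm:main}). When $m=O(d)$ and $LR=O(1)$ it takes $\tO(d^{2.5}+T_f)$ operations. This matches Vaidya's bound for linear programming \cite{Vaidya}, and to our knowledge it is the first subcubic bound, even for $f\equiv0$. It does not match the fastest linear programming algorithms; see Section~\ref{sec:conclusion}.

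Our algorithm changes its metric only polylogarithmically many times. In between it runs a billiard. Billiard samplers were proposed in \cite{GP,PP}, and we use the exact harmonic trajectories of Pakman and Paninski \cite{PP}. Accelerated $L^2$ convergence of reflected dynamics was shown in \cite{EL,DFZ}. Our entropy estimate adapts the Brenier map argument of Lu \cite{LuJ}; for Hamiltonian Monte Carlo without constraints, the corresponding contraction appears in \cite{MSWW}. To handle $f$ we use the proximal sampler \cite{LST} and a rejection step in the manner of \cite{GLL,FYC}. The new ingredients are the bound on the number of reflections from an arbitrary start (Lemmas~\ref{lem:billiard} and~\ref{lem:count}) and the recentering scheme (Lemma~\ref{lem:center}). Section~\ref{sec:overview} explains how the pieces fit together.

\section{Main result}

We count operations on real numbers. Evaluating an elementary function, or drawing a scalar uniform or Gaussian variable, is one operation. We assume that $A$ has no zero row, and write $s_i(x):=b_i-a_i^\top x$ for the slack of the $i$th constraint. For $x_0\in\mathrm{Int}(K)$ let
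\[
\Gamma:=\max_{i}\max_{x\in K}\frac{s_i(x)}{s_i(x_0)} .
\]
If $K$ contains the ball of radius $r_0$ about $x_0$ and lies in a ball of radius $R$, then $\Gamma\le1+2R/r_0$.

\begin{theorem}[Main result]\label{thm:main}
Suppose we are given 1) $\delta\in(0,1)$ and $L,R>0$, 2) a polytope $K=\{x:Ax\le b\}$ that lies in a ball of radius $R$, 3) a vector $c\in\R^d$ and a value oracle for $f(x)=g(x)+c^\top x$, where $g$ is convex and $L$-Lipschitz on $K$, and 4) a point $x_0\in\mathrm{Int}(K)$. Put
\[
\kappa:=1+L^2R^2,\qquad \mathcal M:=\min\{m^2,\ d\cdot\nnz(A)+d^\omega\}.
\]
Then Algorithm~\ref{alg:main} outputs a point whose law is within total variation distance $\delta$ of $\pi\propto e^{-f}$. Its expected number of operations is
\[
\tO\Big(\mathcal M\,\big(\sqrt{d\kappa}+\kappa\big)+\kappa\,T_f\Big),
\]
where $\tO$ hides factors polylogarithmic in $m$, $\kappa$, $1/\delta$, $\Gamma$ and $2+\|c\|R$.
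\end{theorem}

The case $c=0$ is the Lipschitz setting of \cite{MV24}. If $x_0$ comes from a $w$-warm distribution, $\Gamma$ can be replaced by $w$ inside the logarithms (Appendix~\ref{app}). Since $\mathcal M\le d(\nnz(A)+d^2)$, our bound is never larger than \eqref{eq:MV}, up to logarithmic factors. The number of evaluations of $f$ drops from $md+d\kappa$ to $\kappa$. When $m=O(d)$ and $T_f=O(d^2)$, the runtime improves by a factor of order at least $d$ for every $\kappa$, and by $d^{1.5}$ for $\kappa=O(1)$.

Table~\ref{tab} compares runtimes for the uniform distribution. For every $m$, our bound is smaller than each earlier entry by a factor of at least $\sqrt d$. The gain over \cite{GSTY} is at least $d^{\omega-3/2}$.

A $\beta$-smooth convex $f$ is covered with $\kappa=O(1+\beta^2R^4)$, after $d+1$ extra evaluations (Appendix~\ref{app}). For $m=O(d)$ this improves on the smooth case of \cite{MV24} whenever $\beta R^2\ll d$. For larger $\beta R^2$, their warm-start bound can be smaller than ours.

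\begin{table}[h]
\centering
\begin{tabular}{llll}
\hline
Reference & Start & Operations & When $m=O(d)$\\
\hline
\cite{JLLV}, as stated in \cite{GSTY} & cold & $md^{3.69}$ & $d^{4.69}$\\
\cite{CK,LuY} & warm & $md^{\omega+1}$ & $d^{\omega+2}$\\
\cite{LV18} & cold & $m^2d^{\omega-1/3}$ & $d^{\omega+5/3}$\\
\cite{MV24} & warm & $md\,(\nnz(A)+d^2)$ & $d^4$\\
\cite{GSTY} & cold & $m^2d^{\omega-1}$ & $d^{\omega+1}$\\
Theorem~\ref{thm:main} & cold & $\min\{m^2d^{1/2},\ d^{3/2}\nnz(A)+d^{\omega+1/2}\}$ & $d^{2.5}$\\
\hline
\end{tabular}
\caption{Uniform sampling from a polytope that has not been rounded, up to logarithmic factors.}\label{tab}
\end{table}

\section{Algorithm}

We write $\|u\|_H^2:=u^\top Hu$, and $\mathbb B(r)$ for the Euclidean ball of radius $r$ about the origin.

\paragraph{Frames.}
A \emph{$\nu$-frame} for a point $y\in K$ consists of $z\in\mathrm{Int}(K)$ and weights $w_1,\dots,w_m\ge0$ such that, with $H:=\sum_iw_ia_ia_i^\top/s_i(z)^2$,
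\begin{itemize}
\item[(F1)] $s_i(z)\ge s_i(y)/2$ for all $i$;
\item[(F2)] $\sum_iw_i\,s_i(x)/s_i(z)\le\nu$ for all $x\in K$;
\item[(F3)] $|a_i^\top u|\le s_i(z)\|u\|_H$ for all $i$ and all $u\in\R^d$.
\end{itemize}
Lemma~\ref{lem:frames} constructs frames with $\nu=4m$ and with $\nu=\tO(d)$. We use the first construction if $\mathcal M=m^2$ and the second otherwise. We always take $\nu\ge2d$.

\paragraph{Parameters.}
Fix a large absolute constant $C_0$, and then a large absolute constant $C_1$. Set
\[
\ell:=\Big\lceil C_1\log\frac{2m\kappa}{\delta}\Big\rceil,\quad
\Lambda:=C_0\nu\ell^2,\quad r:=\Lambda^{-1/2},\quad \lambda:=64\kappa\ell,\quad
\Delta:=2d+2LR+2\log\frac4\delta+1 .
\]
Each frame defines a matrix $D$ and a \emph{damped distribution} $\pi_{z,D}$ by
\[
D:=\frac{H}{\Lambda}+\frac{I}{4R^2},\qquad \pi_{z,D}(x)\propto\pi(x)\exp\big(-\tfrac12\|x-z\|_D^2\big).
\]

\begin{algorithm}[H]
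\caption{Sampling by recentering}\label{alg:main}
\If{$c\ne0$}{
Find $x_1\in K$ with $c^\top x_1\le\min_Kc^\top x+1$\;
Add the constraint $c^\top x\le c^\top x_1+\Delta-1$ to $K$, and restrict $\pi$ accordingly\;
Set $x_0\leftarrow x_1+(x_0-x_1)/(1+2\|c\|R)$\;}
Set $y\leftarrow x_0$\;
\For{$t=1,\dots,\ell$}{
Compute a $\nu$-frame for $y$ and its matrix $D$\;
Draw $64\ell$ points by independent calls to $\mathbf{Sample}(z,D)$, and let $y$ be their average\;}
Accept each point $x$ of the last round with probability $\exp(\frac12\|x-z\|_D^2-1)$ if $\|x-z\|_D^2\le2$, and reject it otherwise\;
Output the first accepted point, or $x_0$ if there is none\;
\end{algorithm}

\paragraph{The billiard step.}
Let $U$ be a quadratic function with Hessian $\alpha^2I$, where $\alpha>0$. A \emph{billiard step} for $U$ from a point $X_0\in K$ draws $V_0\sim N(0,I)$ and an independent exponential time $\tau$ of mean $1/\alpha$. It follows the equations
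\[
\dot X_t=V_t,\qquad \dot V_t=-\nabla U(X_t)
\]
and returns $X_\tau$. When $X_t$ reaches a facet with inward unit normal $n$, the velocity is \emph{reflected}:
\[
V\leftarrow V-\ip Vn\,n+\zeta n,
\]
where $\zeta$ is a fresh random variable with density $\zeta e^{-\zeta^2/2}$ on $(0,\infty)$. This is a form of the thermal wall of kinetic theory.

\paragraph{Sampling the damped distribution.}
Algorithm~\ref{alg:sample} is written in \emph{normalized coordinates}, in which $z=0$ and $D=I$. We keep the names $K,g,c$ for the transformed objects. For $Y\in\R^d$ let
\[
U_Y(x):=c^\top x+\tfrac12\|x\|^2+\tfrac\lambda2\|x-Y\|^2,\qquad
B_Y:=\Delta+\nu+\lambda(\|Y\|+\sqrt\nu)^2,\qquad \eps_Y:=\frac1{2d+B_Y}.
\]

\begin{algorithm}[H]
\caption{$\mathbf{Sample}(z,D)$}\label{alg:sample}
Draw $X$ uniformly from $\mathbb B(r)$, and set $J:=\lceil3(1+\lambda)\ell\rceil$\;
\For{$j=0,\dots,J-1$}{
Draw $Y\sim N(X,I/\lambda)$\;
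\For{$i=0,\dots,8\ell$}{
Draw $u$ uniformly from $\mathbb B(r)$, and set $Z_i\leftarrow(1-\eps_Y)X+\eps_Yu$\;
Apply $12\ell$ billiard steps for $U_Y$ to $Z_i$\;}
For $i=1,\dots,8\ell$, accept $Z_i$ with probability $\min\{1,e^{g(Z_0)-g(Z_i)-1}\}$\;
Replace $X$ by the first accepted point, if there is one\;}
Return $X$. If the total number of reflections ever reaches $e^{\ell/2}$, stop and return the origin\;
\end{algorithm}

\section{Overview of proof of main result}\label{sec:overview}

\paragraph{The cost of barrier walks.}
Take $f\equiv0$ and $m=O(d)$. The general bound on the Poincar\'e constant in the log-barrier metric is of order $m$. It gives about $m$ steps for a diffusive chain with steps of unit size, a count that \cite{GSTY} attains. Each such step changes the metric substantially and costs a matrix inversion. We avoid both costs by using ballistic motion in a fixed metric.

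\paragraph{A billiard in a fixed metric.}
Suppose that $K$ contains the unit $H$-ball about $z$. The damped distribution is $(1/\Lambda)$-strongly log-concave in this metric, and the billiard removes a constant fraction of the relative entropy in time $\sqrt\Lambda$. It makes about $d$ reflections per unit time, and a reflection costs $O(m)$ operations once a Gram matrix is stored. With $\Lambda=\tO(d)$ the total is $\tO(d^{2.5})$.

Both the contraction and the count come from differentiating $\ip{V_t}{\Psi(X_t)-X_t}$ for a map $\Psi$ into $K$. Reflections can only increase this quantity. A Brenier map $\Psi$ gives the contraction. The constant map $\Psi\equiv z$ bounds the total impulse from the walls. Each reflection carries an impulse of at least $\zeta$, so this also bounds the number of reflections. Mirror reflections would not allow this last deduction, since grazing hits carry almost no impulse.

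\paragraph{Recentering.}
The damping can be removed by rejection if $\E_\pi\|x-z\|_H^2=O(\nu)$. This holds if no slack of $z$ is much smaller than its mean under $\pi$. We therefore measure the quality of a point $y$ by
\[
\rho(y):=\max_i\frac{\E_\pi s_i}{s_i(y)} .
\]
By (F1), the ratios $\E_\pi s_i/s_i(z)$ are at most $2\rho(y)$. By (F2), their weighted sum is at most $\nu$. Hence $\E_\pi\|x-z\|_H^2$ is of order $\nu\rho(y)$, which is linear in $\rho(y)$, and $\KL(\pi\|\pi_{z,D})=O(1+\nu\rho(y)/\Lambda)$.

Slacks have exponential tails under $\pi_{z,D}$, so the centroid $y'$ of $\pi_{z,D}$ satisfies $\rho(y')=O(1+\KL(\pi\|\pi_{z,D}))$. When $\Lambda$ is a large multiple of $\nu$, each round therefore halves $\rho$, up to an additive constant. Consecutive damped distributions may be far apart. This is why the billiard must be analyzed from an arbitrary start.

\paragraph{Handling $f$.}
The proximal sampler reduces the problem to $\tO(\kappa)$ narrow truncated Gaussians, on each of which $g$ is nearly constant. The number of reflections in a step depends on how far that step starts from equilibrium. These distances are bounded by the decrements of the relative entropy, so they telescope. This gives the factor $\sqrt{d\kappa}+\kappa$ in place of $\kappa\sqrt d$.

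\section{Preliminaries needed for the proof}

A random variable inside $\KL(\cdot\|\cdot)$ stands for its law. We use the chain rule, the data processing inequality, Pinsker's inequality, and the Donsker--Varadhan inequality
\begin{equation}\label{eq:DV}
\E_q\psi\le\KL(q\|\mu)+\log\E_\mu e^{\psi}.
\end{equation}
Applying \eqref{eq:DV} to linear functions and to $\|v\|^2/4$ shows that
\begin{equation}\label{eq:gauss}
\KL(V\|N(0,I))\le h\quad\Longrightarrow\quad\|\E V\|^2\le2h\ \text{ and }\ \E\|V\|^2\le2d+4h .
\end{equation}

\begin{lemma}[Log-concave measures; see \cite{BGVV,Villani}]\label{lem:lc}
Let $\mu$ be a log-concave probability density on $\R^d$.
\begin{enumerate}
\item[(a)] If $s$ is affine and non-negative on the support of $\mu$, then $\E_\mu s^k\le k!\,(\E_\mu s)^k$ for all integers $k\ge1$.
\item[(b)] (Borell) For an absolute constant $C$, every norm, every $z$ and every $t\ge1$, we have $\mu\big(\|x-z\|\ge Ct\,(\E_\mu\|x-z\|^2)^{1/2}\big)\le e^{-t}$.
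\item[(c)] (Herbst) If $\mu$ is $\alpha^2$-strongly log-concave and $\psi$ is $G$-Lipschitz on its support, then $\E_\mu e^{t(\psi-\E_\mu\psi)}\le e^{t^2G^2/(2\alpha^2)}$ for all $t\in\R$. Hence $|\E_q\psi-\E_\mu\psi|\le(G/\alpha)\sqrt{2\KL(q\|\mu)}$ for every $q$.
\end{enumerate}
\end{lemma}

\begin{lemma}[Brenier, McCann; see {\cite[Chapters 2 and 4]{Villani}}]\label{lem:brenier}
Let $q,\gamma$ be probability densities on a convex body $K$. There is a convex $\varphi:\R^d\to\R$, with subgradients in $K$, such that $\nabla\varphi$ pushes $q$ forward to $\gamma$. Let $S$ be the density of the absolutely continuous part of its distributional Hessian. Then $q(x)=\gamma(\nabla\varphi(x))\det S(x)$ for $q$-almost every $x$.
\end{lemma}

\begin{lemma}[Proximal sampler \cite{CCSW,CE}]\label{lem:prox}
Let $p$ be $1$-strongly log-concave. Given $X$, draw $Y\sim N(X,I/\lambda)$, and then draw $X'$ from the density $p_Y(x)\propto p(x)e^{-\lambda\|x-Y\|^2/2}$. Then $\KL(X'\|p)\le\frac{\lambda}{1+\lambda}\KL(X\|p)$.
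\end{lemma}

\begin{lemma}[Path following \cite{NN,Vaidya,LS15}]\label{lem:ipm}
Let $\Phi$ be a $\nu_0$-self-concordant barrier for $K$, with minimizer $z^*$. From $x_0$, path following takes $O(\sqrt{\nu_0}\log(\nu_0\Gamma))$ Newton steps to find a point $z$ with Newton decrement at most $1/10$. Such a point satisfies $s_i(z)\ge s_i(z^*)/2$ for all $i$, and $|\ip{\nabla\Phi(z)}{x-z}|=O(\nu_0)$ for all $x\in K$. Another $\tO(\sqrt{\nu_0})$ steps minimize $c^\top x$ to additive error $1$. For the log-barrier $-\sum_i\log s_i$, the total cost is $\tO(m^{1.5}d)$ operations.
\end{lemma}

If the Hessian is known only up to a polylogarithmic factor, each Newton step can be replaced by polylogarithmically many gradient steps preconditioned by the approximate Hessian.

\begin{lemma}[Lewis weight barrier; {\cite[Theorem 3 and Section 5]{LS19}} and \cite{FLPS}]\label{lem:LS}
The polytope $K$ has a $\nu_0$-self-concordant barrier $\phi$ with $\nu_0=d\,\mathrm{polylog}(m)$ and the following properties. There are weights $\sigma_i(x)\ge0$ with $\sum_i\sigma_i(x)\le\nu_0$ and $\nabla\phi(x)=\sum_i\sigma_i(x)a_i/s_i(x)$. The matrix $H_x=\sum_i\sigma_i(x)a_ia_i^\top/s_i(x)^2$ satisfies $H_x\preceq\nabla^2\phi(x)\preceq O(\log m)H_x$. The weights can be found to relative error $\eps$ by $\mathrm{polylog}(m/\eps)$ computations of leverage scores of row rescalings of $A$.
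\end{lemma}

One computation of leverage scores costs $O(d\cdot\nnz(A)+d^\omega)$ operations.

\section{Proof of the main result}

We first analyze one billiard step (Lemmas~\ref{lem:inv} and~\ref{lem:billiard}). We then treat frames and recentering (Lemmas~\ref{lem:geom}--\ref{lem:center}), followed by Algorithm~\ref{alg:sample} (Lemmas~\ref{lem:step}--\ref{lem:sample}). The proof of Theorem~\ref{thm:main} comes last. In the lemmas, $K$ and $\pi$ are the polytope and the distribution after the first four lines of Algorithm~\ref{alg:main}. In particular, $c^\top x$ varies by at most $\Delta$ on $K$.

\begin{lemma}\label{lem:inv}
Let $\gamma\propto e^{-U}$ on $K$. From any absolutely continuous initial law, the billiard dynamics is almost surely defined for all time and has finitely many reflections in each bounded interval. It preserves $\gamma\otimes N(0,I)$.
\end{lemma}

\begin{proof}
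We use the classical representation of a billiard as a suspension flow \cite{CFS}. Let $\varpi(x,v)=e^{-U(x)-\|v\|^2/2}$. Let $\Sigma_\pm$ be the set of pairs $(x,v)$ with $x$ in the relative interior of a facet and $\pm\ip vn>0$. Equip it with the finite flux measure $\mu_\pm=|\ip vn|\,\varpi\,dS(x)\,dv$.

The flow without walls is periodic and preserves $\varpi\,dx\,dv$. Orbits that meet a face of codimension two, or are tangent to a facet, form a null set. By the flux formula, flight to the next wall carries $\mu_+$ to $\mu_-$. It also identifies $\mu_+\otimes dt$, for $t$ below the flight time, with $\varpi\,dx\,dv$ on the orbits that meet $\partial K$.

Under $\mu_\pm$, the normal speed has density $\zeta e^{-\zeta^2/2}$ and is independent of the position and the tangential velocity. So reflection carries $\mu_-$ to $\mu_+$. The states just after reflections thus form a Markov chain with finite invariant measure $\mu_+$. Flight times are positive, so by Poincar\'e recurrence their sum diverges almost surely. The suspension flow over this stationary chain preserves $\mu_+\otimes dt$. Orbits that never meet $\partial K$ follow the flow without walls, which preserves their measure as well.
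\end{proof}

\begin{lemma}\label{lem:billiard}
Let $U$ have Hessian $\alpha^2I$, let $\gamma\propto e^{-U}$ on $K$, and suppose $\KL(X_0\|\gamma)\le h<\infty$. Let $X$ be the output of a billiard step from $X_0$, and let $N$ be its number of reflections.
\begin{enumerate}
\item[(a)] $\KL(X\|\gamma)\le\frac34h$.
\item[(b)] If $\mathbb B(r)\subseteq K\subseteq\mathbb B(\sqrt\nu)$, then
$r\,\E N\le\sqrt{2\nu h}+\alpha^{-1}\big(2d+4h-\E\ip{\nabla U(X)}{X}\big)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $(X,V)=(X_\tau,V_\tau)$, $h_x=\KL(X\|\gamma)$ and $h_v=\E\,\KL(\mathrm{law}(V\mid X)\,\|\,N(0,I))$. By Lemma~\ref{lem:inv}, data processing and the chain rule, $h_x+h_v\le h$. By \eqref{eq:gauss},
\begin{equation}\label{eq:V}
\E\|V\|^2\le2d+4h,\qquad\E\big\|\E[V\mid X]\big\|^2\le2h_v .
\end{equation}

Let $\Psi:\R^d\to K$ be smooth, and put $F_t=\ip{V_t}{\Psi(X_t)-X_t}$. Between reflections, the derivative of $F_t$ is
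\[
G_t=V_t^\top(\nabla\Psi(X_t)-I)V_t-\ip{\nabla U(X_t)}{\Psi(X_t)-X_t}.
\]
A reflection adds $(\zeta+|\ip{V_{t-}}n|)\,n$ to the velocity. Since $\Psi(X_t)\in K$, it increases $F_t$ by at least $\zeta\ip n{\Psi(X_t)-X_t}\ge0$. Let $\mathcal J$ be the sum of the jumps of $F_t$ up to time $\tau$. We have $\E F_0=0$. Since $\tau$ is an independent exponential time, $\E\int_0^\tau G_t\,dt=\alpha^{-1}\E G_\tau$, and \eqref{eq:V} gives the needed integrability. Hence
\begin{equation}\label{eq:virial}
0\le\E\mathcal J=\E\ip V{\Psi(X)-X}-\frac1\alpha\,\E\Big[V^\top(\nabla\Psi(X)-I)V-\ip{\nabla U(X)}{\Psi(X)-X}\Big].
\end{equation}

For (b), take $\Psi\equiv0$. Each jump is then at least $\zeta r$. Whether the $k$th reflection occurs before $\tau$ is independent of its variable $\zeta$, and $\E\zeta\ge1$. So $\E\mathcal J\ge r\,\E N$. Now use \eqref{eq:V} and $\|X\|\le\sqrt\nu$ in \eqref{eq:virial}.

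For (a), let $q$ be the density of $X$. Take $\varphi$ and $S$ from Lemma~\ref{lem:brenier}, and put $T=\nabla\varphi$. Apply \eqref{eq:virial} to mollifications of $T$, which take values in $K$ by convexity. They converge to $T$ almost everywhere. Their derivatives are positive semidefinite and converge to $S$ almost everywhere. Fatou's lemma and dominated convergence give
\begin{equation}\label{eq:limit}
\E\Big[V^\top(S(X)-I)V-\ip{\nabla U(X)}{T(X)-X}\Big]\le\alpha\,\E\ip V{T(X)-X}.
\end{equation}
A standard Gaussian $v$ satisfies $\E e^{v^\top(I-S)v/2}=(\det S)^{-1/2}$ for $S\succ0$. So \eqref{eq:DV}, applied conditionally on $X$, and Lemma~\ref{lem:brenier} give
\[
\E\,V^\top(S(X)-I)V\ \ge\ \E\log\det S(X)-2h_v\ =\ h_x+\E[U(T(X))-U(X)]-2h_v .
\]
Let $W^2=\E\|T(X)-X\|^2$. As $U$ is quadratic, the left side of \eqref{eq:limit} is at least $h_x-2h_v+\alpha^2W^2/2$. By \eqref{eq:V}, the right side is at most $\alpha W\sqrt{2h_v}\le h_v+\alpha^2W^2/2$. Therefore $h_x\le3h_v\le3(h-h_x)$, which proves (a).
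\end{proof}

\begin{lemma}\label{lem:geom}
Every $\nu$-frame for $y$ satisfies $\E_\pi\|x-z\|_H^2\le\nu(4\rho(y)+1)$. In normalized coordinates, $\mathbb B(r)\subseteq K\subseteq\mathbb B(\sqrt\nu)$, the function $g$ is $2LR$-Lipschitz, and $|c^\top x|\le\Delta$ on $K$.
\end{lemma}

\begin{proof}
For $x\in K$ let $t_i=s_i(x)/s_i(z)\ge0$. Property (F2) at $z$ gives $\sum_iw_i\le\nu$, so
\begin{equation}\label{eq:ratios}
\|x-z\|_H^2=\sum_iw_i(t_i-1)^2\le\sum_iw_it_i^2+\nu .
\end{equation}
By Lemma~\ref{lem:lc}(a) and (F1), $\E_\pi t_i^2\le2(\E_\pi t_i)^2\le4\rho(y)\,\E_\pi t_i$. By (F2), $\sum_iw_i\E_\pi t_i\le\nu$. This proves the first claim.

By (F3), $t_i\le1+\|x-z\|_H$. So \eqref{eq:ratios} and (F2) give $\|x-z\|_H^2\le\nu(2+\|x-z\|_H)$, whence $\|x-z\|_H\le2\nu$. Thus $\|x-z\|_D^2\le4\nu^2/\Lambda+1\le\nu$. If $\|u\|_D\le r$, then $\|u\|_H\le1$, and $z+u\in K$ by (F3). The last two claims follow from $D\succeq I/(4R^2)$ and $z\in K$.
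\end{proof}

\begin{lemma}\label{lem:frames}
For any $y\in K$, one can compute a $4m$-frame in $\tO(m^{1.5}d)$ operations, and a $(d\,\mathrm{polylog}(m))$-frame in $\tO(\sqrt d\,(d\cdot\nnz(A)+d^\omega))$ operations.
\end{lemma}

\begin{proof}
The minimizer $z^*$ of the log-barrier satisfies $\sum_ia_i/s_i(z^*)=0$, so $\sum_is_i(x)/s_i(z^*)=m$ for all $x$. Use Lemma~\ref{lem:ipm} to find $z_0$ with $s_i(z_0)\ge s_i(z^*)/2$. Then $z=(y+z_0)/2$ and $w_i=1$ form a $4m$-frame.

For the second frame, take $\phi$ from Lemma~\ref{lem:LS}. The function $\Phi(x)=\phi(x)+\phi(2x-y)$ is a $2\nu_0$-self-concordant barrier for $K_y=(y+K)/2$. The point $(y+x_0)/2$ has the same parameter $\Gamma$ in $K_y$ as $x_0$ has in $K$. Let $z\in K_y$ be the point given by Lemma~\ref{lem:ipm} for $\Phi$. It is found in the stated time, and it satisfies (F1). For $x\in K$ and $x'=(y+x)/2$,
\[
\sum_i\sigma_i(z)\Big(\frac{s_i(x')}{s_i(z)}-1\Big)=-\ip{\nabla\phi(z)}{x'-z}
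=-\ip{\nabla\Phi(z)}{x'-z}+\ip{\nabla\phi(2z-y)}{x-(2z-y)} .
\]
The first term on the right is $O(\nu_0)$ by Lemma~\ref{lem:ipm}. The second is at most $\sum_i\sigma_i(2z-y)\le\nu_0$. Since $s_i(x)\le2s_i(x')$, we get $\sum_i\sigma_i(z)s_i(x)/s_i(z)=O(\nu_0)$.

Let $w_i$ be a constant-factor approximation of $\sigma_i(z)$, scaled by $O(\log m)$ so that $H\succeq\nabla^2\phi(z)$. Then (F2) holds with $\nu=O(\nu_0\log m)$. Property (F3) holds because the Dikin ellipsoid of $\phi$ lies in $K$.
\end{proof}

\begin{lemma}[Recentering]\label{lem:center}
Fix a $\nu$-frame for $y$, and let $y'$ be the average of $64\ell$ independent samples from $\pi_{z,D}$. With probability at least $1-me^{-\ell}$,
\[
\rho(y')\le\min\big\{64\nu,\ \tfrac12\rho(y)+100\big\}.
\]
\end{lemma}

\begin{proof}
Write $\mu=\pi_{z,D}$. Since $\E_\pi e^{-\|x-z\|_D^2/2}\le1$, Lemma~\ref{lem:geom} gives
\begin{equation}\label{eq:KLdamp}
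\KL(\pi\|\mu)\le\tfrac12\E_\pi\|x-z\|_D^2\le\min\Big\{\frac\nu2,\ \frac12+\frac{\nu(4\rho(y)+1)}{2\Lambda}\Big\}.
\end{equation}
By Lemma~\ref{lem:lc}(a), $\E_\mu\exp\big(s_i/(2\E_\mu s_i)\big)\le2$. So \eqref{eq:DV} yields
\begin{equation}\label{eq:slack}
\E_\pi s_i\le2\big(\KL(\pi\|\mu)+1\big)\,\E_\mu s_i .
\end{equation}
Lemma~\ref{lem:lc}(a) and the Paley--Zygmund inequality give $\mu(s_i\ge\frac12\E_\mu s_i)\ge\frac18$. By a Chernoff bound, at least a $\frac1{16}$ fraction of the samples lie in this event, except with probability $e^{-\ell}$. So with probability at least $1-me^{-\ell}$ we have $s_i(y')\ge\frac1{32}\E_\mu s_i$ for all $i$. Then $\rho(y')\le64(\KL(\pi\|\mu)+1)$ by \eqref{eq:slack}. The claim follows from \eqref{eq:KLdamp} and $\Lambda\ge256\nu$.
\end{proof}

We now fix a frame and work in normalized coordinates. There the damped distribution is $p\propto\exp(-g(x)-c^\top x-\|x\|^2/2)$ on $K$. Let $\gamma_Y\propto e^{-U_Y}$ on $K$, so that $p_Y\propto e^{-g}\gamma_Y$. The Hessian of $U_Y$ is $\alpha^2I$ with $\alpha^2=1+\lambda$, and $U_Y$ varies by at most $B_Y$ on $K$.

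The \emph{ideal chain} starts from $X^0$ uniform on $\mathbb B(r)$, and draws $Y^j\sim N(X^j,I/\lambda)$ and $X^{j+1}\sim p_{Y^j}$. Put $h_j=\KL(X^j\|p)$. On $\mathbb B(r)$, the potential of $p$ exceeds its minimum by at most $\Delta+2LR+1$. Comparing the volumes of $\mathbb B(r)$ and $\mathbb B(\sqrt\nu)$ gives
\begin{equation}\label{eq:h0}
h_0\le\Delta+2LR+1+d\log\sqrt{\nu\Lambda}=\tO(d+\sqrt\kappa).
\end{equation}
Also $\E\|Y^j\|^2\le\nu+d/\lambda\le2\nu$. By \emph{simulating step $j$} we mean running the inner loop and the acceptance step of Algorithm~\ref{alg:sample} with $(X,Y)=(X^j,Y^j)$, with no limit on reflections. Note that any fixed polynomial in $m$, $\kappa$ and $\ell$ is at most $e^{\ell/8}$ once $C_1$ is large.

\begin{lemma}\label{lem:step}
Conditionally on $(X^j,Y^j)$, the result of simulating step $j$ can be coupled with $X^{j+1}$ so that the overall probability that they differ is $O(\ell e^{-\ell})$.
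\end{lemma}

\begin{proof}
Given $(X,Y)$, the points $Z_i$ are independent. Each starts uniformly on a ball of radius $\eps_Yr$ inside $K$, so its initial relative entropy with respect to $\gamma_Y$ is at most $B_Y+d\log(\sqrt\nu/(\eps_Yr))$. The expectation of this bound is at most $e^{\ell}$. By Lemma~\ref{lem:billiard}(a), the $12\ell$ billiard steps multiply it by at most $e^{-3\ell}$. By Pinsker's inequality, we may treat the $Z_i$ as independent samples from $\gamma_Y$, at a total error of $O(\ell e^{-\ell})$.

Let $\bar g=\E_{\gamma_Y}g$ and $\Omega=\{|g-\bar g|\le\frac12\}$. We have $(2LR)^2/\alpha^2\le1/(16\ell)$, so Lemma~\ref{lem:lc}(c) gives $\gamma_Y(\Omega^c)\le2e^{-2\ell}$ and $\E_{\gamma_Y}e^{2(\bar g-g)}\le2$. By Jensen's inequality,
\begin{equation}\label{eq:ratio}
p_Y/\gamma_Y\le e^{\bar g-g}.
\end{equation}
Cauchy--Schwarz then gives $p_Y(\Omega^c)\le2e^{-\ell}$.

At a further error of $O(\ell e^{-\ell})$, we may draw the $Z_i$ from $\gamma_Y$ conditioned on $\Omega$. Each acceptance probability is then $e^{g(Z_0)-g(Z_i)-1}\in[e^{-2},1]$. So some point is accepted except with probability $e^{-\ell}$, and the first accepted point has law $p_Y$ conditioned on $\Omega$.
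\end{proof}

\begin{lemma}\label{lem:count}
Simulating steps $0,\dots,J-1$ uses $\bar N=\tO(\nu(\sqrt{d\kappa}+\kappa))$ reflections in expectation.
\end{lemma}

\begin{proof}
Fix $j$ and write $(X,Y)=(X^j,Y^j)$. Let $q_Y$ be the law of $X$ given $Y$. Put $k(Y)=\KL(q_Y\|\gamma_Y)$ and $k_j=\E k(Y)$. By \eqref{eq:ratio} and Lemma~\ref{lem:lc}(c),
\[
k(Y)\le\KL(q_Y\|p_Y)+\E_{q_Y}[\bar g-g]\le\KL(q_Y\|p_Y)+\sqrt{k(Y)/8}.
\]
Hence $k(Y)\le2\KL(q_Y\|p_Y)+1$. The chain rule and data processing give
\[
h_j=\KL\big(Y\,\|\,p*N(0,I/\lambda)\big)+\E\,\KL(q_Y\|p_Y)\ge h_{j+1}+\E\,\KL(q_Y\|p_Y).
\]
So $k_j\le2(h_j-h_{j+1})+1$. By \eqref{eq:h0},
\begin{equation}\label{eq:telescope}
\sum_{j<J}k_j\le2h_0+J=\tO(d+\kappa).
\end{equation}

Next we condition on $Y$ alone. For $x,u\in K$, convexity gives $U_Y((1-\eps_Y)x+\eps_Yu)\le U_Y(x)+\eps_YB_Y$. So the image of $\gamma_Y$ under $x\mapsto(1-\eps_Y)x+\eps_Yu$ has density at most $(1-\eps_Y)^{-d}e^{\eps_YB_Y}\gamma_Y\le e\,\gamma_Y$. By data processing, the initial law of $Z_i$ given $Y$ has relative entropy at most $k(Y)+1$ with respect to $\gamma_Y$. The same bound holds after each billiard step.

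Consider one of these billiard steps, with output $Z$ and $N$ reflections. Put $\psi(x)=\ip{Y-x}{x}$. Then
\[
-\ip{\nabla U_Y(x)}{x}=-c^\top x-\|x\|^2+\lambda\psi(x)\le\Delta+\lambda\psi(x).
\]
The function $\psi$ is $(\|Y\|+2\sqrt\nu)$-Lipschitz on $K$. Comparing both $Z$ and $X$ with $\gamma_Y$ through Lemma~\ref{lem:lc}(c), we get
\[
\E[\psi(Z)\mid Y]\le\E[\psi(X)\mid Y]+\frac2\alpha\big(\|Y\|+2\sqrt\nu\big)\sqrt{2(k(Y)+1)} .
\]
Now $\E\psi(X)=0$, because $Y-X$ is a centered Gaussian independent of $X$. Apply Lemma~\ref{lem:billiard}(b) given $Y$, and average over $Y$. Using $\lambda\le\alpha^2$, $\E\|Y\|^2\le2\nu$ and Cauchy--Schwarz,
\[
r\,\E N=O\Big(\sqrt{\nu(1+k_j)}+\frac{\Delta+k_j}{\sqrt\lambda}\Big).
\]
Each value of $j$ involves $O(\ell^2)$ billiard steps. We have $J=\tO(\kappa)$, $1/r=\tO(\sqrt\nu)$ and $\Delta=\tO(d+\sqrt\kappa)$. Summing over $j$, with Cauchy--Schwarz and \eqref{eq:telescope}, gives
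\[
\bar N=\tO\Big(\nu\sqrt{\kappa(d+\kappa)}+\sqrt{\nu\kappa}\,(d+\sqrt\kappa)\Big).
\]
Since $d\le\nu$, this is $\tO(\nu(\sqrt{d\kappa}+\kappa))$.
\end{proof}

\begin{lemma}\label{lem:sample}
For every frame, the output of $\mathbf{Sample}(z,D)$ is within total variation distance $e^{-\ell/4}$ of $\pi_{z,D}$. The expected number of reflections is $\tO(\nu(\sqrt{d\kappa}+\kappa))$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:step}, we can couple Algorithm~\ref{alg:sample} with the ideal chain and its simulated steps. They agree until the algorithm stops, except on an event of probability $\eta=O(J\ell e^{-\ell})$. The expected number of reflections is therefore at most $\bar N+\eta\lceil e^{\ell/2}\rceil\le\bar N+1$. By Markov's inequality, the limit on reflections is reached with probability at most $\eta+\bar Ne^{-\ell/2}$. Finally, Lemma~\ref{lem:prox} gives $h_J\le e^{-3\ell}h_0\le e^{-2\ell}$, so $X^J$ is within total variation distance $e^{-\ell}$ of $p$. These errors sum to at most $e^{-\ell/4}$.
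\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
\textbf{Bounding the runtime.}
The point $x_1$ is found by Lemma~\ref{lem:ipm}, within the time bounds of Lemma~\ref{lem:frames}. Moving $x_0$ multiplies the slack ratios of the old constraints by at most $1+2\|c\|R$. The new constraint has slack at least $\Delta-2$ at the new $x_0$ and at most $\Delta$ on $K$. So $\log\Gamma$ grows only by $O(\log(2+\|c\|R))$.

\emph{Cost of a billiard step.}
Let $\tilde A=AF$ be the constraint matrix in normalized coordinates, where $FF^\top=D^{-1}$. Let $x^*$ be the minimizer of $U_Y$ over $\R^d$. Between reflections,
\[
X_t=x^*+(X_0-x^*)\cos\alpha t+\alpha^{-1}V_0\sin\alpha t .
\]
At the start of a step we compute $\tilde Ax^*$, $\tilde AX_0$ and $\tilde AV_0$ in $O(\nnz(A)+d^2)$ operations. Every slack is then an explicit sinusoid plus a constant. So $O(m)$ operations find the next reflection and advance $X$, $V$, $\tilde AX$ and $\tilde AV$ to it. A reflection in the $i$th constraint adds a multiple of $F^\top a_i$ to $V$, and the same multiple of $AD^{-1}a_i$ to $\tilde AV$.

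\emph{Total cost.}
Algorithm~\ref{alg:main} computes $\ell$ frames and calls $\mathbf{Sample}$ $64\ell^2$ times. It makes $\tO(\kappa)$ billiard steps and $\tO(\kappa)$ evaluations of $f$. By Lemma~\ref{lem:sample}, it makes $\tO(\nu(\sqrt{d\kappa}+\kappa))$ reflections in expectation.
\begin{itemize}
\item If $\mathcal M=m^2$, we have $\nu=4m$. For each frame we store $AF$ and $AD^{-1}A^\top$, at a cost of $\tO(m^2d^{\omega-2})$. A reflection then costs $O(m)$. As $\omega\le5/2$ and $d\le m$, both $m^2d^{\omega-2}$ and $m^{1.5}d$ are at most $m^2\sqrt d$.
\item Otherwise $\nu=\tO(d)$. For each frame we store $AF$ and $AD^{-1}$, at a cost of $\tO(d\cdot\nnz(A)+d^\omega)$. A reflection then costs $O(\nnz(A))$, and a frame costs $\tO(\mathcal M\sqrt d)$.
\end{itemize}
In both cases the total is $\tO(\mathcal M(\sqrt{d\kappa}+\kappa)+\kappa T_f)$.

\medskip\noindent
\textbf{Bounding the total variation distance.}
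We first bound the mass removed by the added constraint. Let $f$ attain its minimum $f^*$ on the original polytope at $x_f$. Convexity gives $f((x+x_f)/2)-f^*\le(f(x)-f^*)/2$, and a change of variables yields $\E_\pi e^{(f-f^*)/2}\le2^d$. Every removed point has $f-f^*\ge\Delta-1-2LR=2d+2\log(4/\delta)$. By Markov's inequality, the removed mass is at most $\delta/4$.

By Lemma~\ref{lem:sample}, we may treat all calls to $\mathbf{Sample}$ as exact, at an error of $64\ell^2e^{-\ell/4}$. The conclusion of Lemma~\ref{lem:center} then holds in every round, except with probability $O(\ell me^{-\ell})$. In that case the point $y$ entering the last round has $\rho(y)\le200+64\nu\,2^{2-\ell}\le201$. By Lemma~\ref{lem:geom}, the last frame satisfies $\E_\pi\|x-z\|_H^2\le805\nu$.

The set $\Omega=\{x\in K:\|x-z\|_D^2\le2\}$ contains $\{x\in K:\|x-z\|_H^2\le\Lambda\}$. So $\pi(\Omega)\ge1-e^{-\ell}$, by Lemma~\ref{lem:lc}(b) and the choice of $C_0$. The final acceptance rule cancels the damping on $\Omega$, so an accepted point has law $\pi$ conditioned on $\Omega$. Each of the $64\ell$ points is accepted with probability at least $\pi(\Omega)/e\ge1/3$. For large $C_1$, the errors sum to at most $\delta$.
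\end{proof}

\section{Conclusion}\label{sec:conclusion}

Theorem~\ref{thm:main} lowers the cost of sampling from a polytope with $O(d)$ constraints to $\tO(d^{2.5})$ and removes the warm start. It also shows that $\tO(d^{1.5})$ reflections suffice for uniform sampling, with only polylogarithmic dependence on $m$.

The natural goal is to sample in the time needed for linear programming. A sampler for $e^{-c^\top x}$ solves linear programs, so a faster sampler would also give a faster linear programming algorithm. We have not reached this goal. For $m=O(d)$ and current values of $\omega$, linear programming takes about $d^\omega$ operations \cite{CLS,JSWZ}. The remaining gap is about $d^{0.13}$ with the bound $\omega<2.372$, and $d^{1/4}$ with the recently announced bound $\omega\le9/4$ \cite{OAI}. Our factor $\sqrt d$ comes from the choice $\Lambda\ge\nu$, since a frame controls only the trace of the covariance of $\pi$.

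Two further questions remain. For dense $A$ with $m\gg d$, can the time $\tO(\sqrt d\,(\nnz(A)+d^2))$ of \cite{LS15} be matched? For $\beta$-smooth $f$, can $\kappa$ be taken to be $1+\min\{\beta^2R^4,\,d\beta R^2\}$?

\appendix

\section{Smooth potentials and warm starts}\label{app}

\paragraph{Smooth potentials.}
Let $f$ be convex and $\beta$-smooth on $K$. Choose $0<t\le R/\sqrt d$ so that $x_0+te_j\in K$ for all $j$, and set $c_j=(f(x_0+te_j)-f(x_0))/t$. Then $\|c-\nabla f(x_0)\|\le\beta R/2$. Since $K$ has diameter at most $2R$, the function $g(x)=f(x)-c^\top x$ is $3\beta R$-Lipschitz on $K$. So Theorem~\ref{thm:main} applies with $\kappa=1+9\beta^2R^4$, and the size of $\nabla f(x_0)$ enters only through logarithms.

\paragraph{Warm starts.}
Let $c=0$, and let $x_0$ have density at most $w\pi$. Write $\upsilon$ for the uniform distribution on $K$. The classical centroid bound gives $\max_Ks_i\le(d+1)\E_\upsilon s_i$. We have $\KL(\upsilon\|\pi)\le2LR$, so the argument for \eqref{eq:slack} gives $\E_\upsilon s_i\le2(2LR+1)\E_\pi s_i$. The small ball estimate for log-concave variables \cite{BGVV} gives $\pi(s_i\le\eps\,\E_\pi s_i)=O(\eps)$.

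By a union bound over $i$, with probability at least $1-\delta$ we have $\Gamma=O(wmd\sqrt\kappa/\delta)$. Stopping the path following at the corresponding number of steps adds at most $\delta$ to the error. As in \cite{MV24}, the runtime then does not depend on the inner radius of $K$.

\end{document}
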